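\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\nat}{\mathrm{nat}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
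\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Annihilators of Cremona actions and natural bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq 3$, we determine the rational actions of $\PGL_{n+1}(\C)$, on varieties of any dimension, that extend to the Cremona group of $\bP^n$. They are the natural bundles of finite order over configurations of points of $\bP^n$. Every extension agrees with the natural one on the group generated by the linear, monomial and elementary transformations. The main step is to attach to an extension a representation of the Lie algebra of polynomial vector fields, and to show that it is a differential operator.
\end{abstract}

\maketitle

\section*{Introduction}

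The Cremona group $\Cr_n$ of birational transformations of $\bP^n_{\C}$ acts birationally on many varieties other than $\bP^n$. The obvious ones are the products and symmetric powers of $\bP^n$, and the bundles of tensors, connections or jets over them. It is difficult to decide whether there are others. Cantat proved that a variety with a faithful action of $\Cr_n$ has dimension at least $n$, and is rational in the case of equality \cite{Can14}. On larger varieties unexpected actions do occur. Gizatullin asked which linear actions of $\PGL_3$ extend to $\Cr_2$, and found extensions for the spaces of plane conics, cubics and quartics \cite{Giz99}. His action on conics is not one of the obvious ones, since the stabilizer of a smooth conic has no finite orbit in the plane.

A homomorphism $\Cr_n\to\Bir(M)$ is called \emph{algebraic} if its restriction to $\PGL_{n+1}$ is a rational action. Urech took up the classification of these homomorphisms in \cite{Ure18}. He classified the algebraic embeddings of $\Cr_2$ when $M$ is a threefold, and for every $n$ he determined which actions of $\PGL_{n+1}$ on smooth projective varieties of dimension $n+1$ extend to $\Cr_n$. As far as we know, the extension problem has remained open whenever $\dim M\geq n+2$.

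The purpose of this paper is to solve it for all $n\geq3$, with no restriction on $M$; see Theorem \ref{thm:main} and Corollary \ref{cor:extend}. A rational action of $\PGL_{n+1}$ extends to $\Cr_n$ exactly when it is birational to a \emph{natural} one, that is, to a bundle associated with the $r$-jets of frames at $k$ points of $\bP^n$, for some $r$ and $k$. Moreover, any extension equals the natural one on the subgroup $\Gamma_n$ generated by $\PGL_{n+1}$, the monomial maps, and the maps $x_1\mapsto x_1+f(x_2,\dots,x_n)$ with $f$ rational. In particular, Gizatullin's action on conics has no analogue for quadrics in higher dimension. The statement is false for $n=2$, and it becomes false if $\Gamma_n$ is replaced by $\Cr_n$ (Example \ref{ex:sharp}). We do not treat homomorphisms that are not algebraic.

Our method comes from the work of Bouaziz and Rocha \cite{BR23}. They consider a finitely generated module over the ring of functions $A$ of a smooth affine variety, with a compatible action of the Lie algebra $\cV$ of vector fields. The elements
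\[
\Omega_p(f,\eta)=(f\otimes 1-1\otimes f)^p(1\otimes\eta)\in A\#\cV
\]
act $A$-linearly, so they lie in a module of finite rank, and their brackets then force them to vanish for large $p$. Thus the representation of $\cV$ is a differential operator, and it can be localized. We apply this reasoning to the function field $L$ of $M$, where the finiteness is that of $\dim_L\Der(L)$. The diagonal is replaced by a finite set of $\overline{L}$-points of $\A^n$, which becomes the base of the natural bundle. A new difficulty is that no representation of $\cV$ is given in advance. We construct one from the triangular subgroups of $\Cr_n$, and localization is what makes this possible.

The result is a birational counterpart of the finite order theorem for natural bundles \cite{PT77,ET79} and of the structure theorems of Chen and Mann for actions of diffeomorphism groups \cite{CM23}, although we use neither. The fact that subalgebras of finite codimension in a Lie algebra of vector fields are governed by finitely many points goes back to Amemiya and Grabowski \cite{Ame75,Gra78}. Proposition \ref{prop:annrho} is a version of it.

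The paper is arranged as follows. Section \ref{sec:prelim} fixes the notation and defines natural actions. Section \ref{sec:lie} contains two lemmas on brackets, which we use in Section \ref{sec:ann} to produce annihilators of finite codimension. In Section \ref{sec:loc} we pass from polynomial to rational coefficients. In Section \ref{sec:rep} we construct the representation of $\cV$. Section \ref{sec:global} contains the main theorem and its consequences.

\section{Preliminaries}\label{sec:prelim}

The ground field is $\C$, varieties are irreducible, and $n\geq3$. We write $A=\C[x_1,\dots,x_n]$, $K=\C(x_1,\dots,x_n)$ and $\cV=\Der(A)$. The elements of $A$ and $K$ that do not involve $x_i$ form the subrings $A_i$ and $K_i$. We fix a variety $M$ with function field $L$. We regard $\Cr_n$ and $\Bir(M)$ as the groups of $\C$-automorphisms of $K$ and $L$, and we compose their elements as field automorphisms. For a derivation $\delta$ we put ${}^g\delta=g\delta g^{-1}$.

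Let $S$ be a smooth variety. Elements $g_s\in\Bir(M)$, $s\in S$, form a \emph{family} if there is a rational map $S\times M\dashrightarrow M$ which is defined at the generic point of each $\{s\}\times M$ and has comorphism $g_s$ there. A product of families is a family. A family has a Taylor expansion at each point of $S$, and the expansion of a product is the product of the expansions. If $S$ is a neighbourhood of $0$ in $\A^1$ and $g_0=1$, the expansion is $1+t\delta+\cdots$ for some $\delta\in\Der(L)$, which we call the \emph{velocity}. For $w\in\Der(L)$ we then have
\begin{equation}\label{eq:diff}
{}^{g_t}w=\sum_{j=0}^N t^jw_j\ \text{ for all } t\in S\quad\Longrightarrow\quad[\delta,w]=w_1,
\end{equation}
as one sees by expanding $g_tw=(\sum t^jw_j)g_t$.

A \emph{rational action} of an algebraic group is a homomorphism to $\Bir(M)$ which is a family. It becomes regular on a suitable birational model of $M$ \cite{Wei55}, and its differential is a homomorphism of Lie algebras with values in $\Der(L)$. A rational action of $\Ga$ with velocity $\delta$ has expansion $\exp(t\delta)$, so it is determined by $\delta$. We call it the \emph{flow} of $\delta$. A derivation $\delta$ has a flow if and only if $\exp(t\delta)L\subset L(t)$ inside $L((t))$ \cite{DL16}.

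Let $r\geq1$. Denote by $P_r$ the variety of $r$-jets at $0$ of maps $\A^n\to\A^n$ that are \'etale at $0$, and by $G_r$ the group of those jets that fix $0$. Then $P_r\cong\A^n\times G_r$ is a principal $G_r$-bundle over $\A^n$, and $G_r$ is the semidirect product of $\GL_n$ and a unipotent group. The group $\Cr_n$ acts birationally on $P_r$ and commutes with $G_r$. Likewise $\cV$ acts on $P_r$ by vector fields. At a point $\pi$ over $y\in\A^n$, this action gives an isomorphism
\begin{equation}\label{eq:frames}
\cV/\fm_y^{r+1}\cV\cong T_\pi P_r.
\end{equation}

\begin{definition}
Let $k\geq0$, let $H$ be a subgroup of the symmetric group $S_k$, and let $F$ be a variety with an action of $\cG=G_r^k\rtimes H$. The group $\Cr_n$ acts diagonally on $P_r^k$ and trivially on $F$, hence it acts on the field $\C(P_r^k\times F)^{\cG}$. An action of $\Cr_n$ on $M$ is \emph{natural} if it is obtained from an isomorphism of $L$ with such a field.
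\end{definition}

Natural actions are algebraic. They satisfy $\dim M=kn+\dim F$, and they come with an equivariant dominant rational map $M\dashrightarrow\Sym^k\bP^n$.

\begin{example}
For $k=r=1$ we obtain the tensor bundles and their projectivizations. For $k=1$ and $r=2$ we obtain, among others, the bundle of affine connections. If $F$ is a point, we obtain $(\bP^n)^k/H$.
\end{example}

From now on we fix an algebraic homomorphism $\Phi\colon\Cr_n\to\Bir(M)$, and we write $d\Phi$ for the differential of its restriction to $\PGL_{n+1}$. Call $\xi\in\Der(K)$ \emph{straight} if it is zero or conjugate to $\partial_1$ under $\Cr_n$. The flow $\exp(t\xi)$ is then conjugate to a group of translations, so $\Phi(\exp t\xi)$ is a rational action of $\Ga$. Let $v(\xi)\in\Der(L)$ be its velocity. By construction
\begin{equation}\label{eq:equiv}
v({}^g\xi)={}^{\Phi(g)}v(\xi)\qquad\text{for all } g\in\Cr_n.
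\end{equation}

For $f\in K_i$ and $u\in K_i^\times$, consider the following transformations, which fix the $x_j$ with $j\neq i$:
\[
U_i(f)\colon x_i\mapsto x_i+f,\qquad U_i^-(f)\colon x_i\mapsto\frac{x_i}{1-fx_i},\qquad D_i(u)\colon x_i\mapsto ux_i.
\]
Thus $U_i(f)=\exp(f\partial_i)$ and $U_i^-(f)=\exp(fx_i^2\partial_i)$. They are conjugate under the map $x_i\mapsto-1/x_i$, which equals $U_i(1)U_i^-(1)U_i(1)$. We also have
\begin{equation}\label{eq:torus}
{}^{D_i(u)}(f\partial_i)=u^{-1}f\partial_i,\qquad {}^{D_i(u)}(fx_i^2\partial_i)=ufx_i^2\partial_i.
\end{equation}
So $f\partial_i$ and $fx_i^2\partial_i$ are straight, and we may define
\[
e_i(f)=v(f\partial_i),\qquad e_i^-(f)=v(fx_i^2\partial_i),\qquad h_i(f)=\tfrac12[e_i(f),e_i^-(1)].
\]
The element $h_i(f)$ will turn out to represent $fx_i\partial_i$. Whatever we prove for particular indices holds for all indices, by permuting the coordinates.

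\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item The maps $e_1$, $e_1^-$ and $h_1$ are $\C$-linear, and the values of $e_1$ commute with each other.
\item Let $\gamma_t$ be a family in $\Cr_n$ with $\gamma_0=1$ and velocity $\eta$, which fixes $x_1$ and maps $A_1$ into $A_1[t]$. If $\Phi(\gamma_t)$ is a family with velocity $w$, then for all $f\in A_1$,
\[
[w,e_1(f)]=e_1(\eta f),\qquad [w,h_1(f)]=h_1(\eta f).
\]
\end{enumerate}
In particular, for $g\in\C[x_3,\dots,x_n]$ and $f\in A_1$,
\begin{equation}\label{eq:tri}
[e_2(g),e_1(f)]=e_1(g\,\partial_2f),\qquad[e_2(g),h_1(f)]=h_1(g\,\partial_2f).
\end{equation}
\end{lemma}

\begin{proof}
For (1), apply $\Phi$ to $U_1(tf+tf')=U_1(tf)U_1(tf')=U_1(tf')U_1(tf)$ and to the same identities for $U_1^-$. For (2), formula \eqref{eq:equiv} shows that conjugation by $\Phi(\gamma_t)$ sends $e_1(f)$ to $e_1(\gamma_tf)$ and fixes $e_1^-(1)$. Hence it sends $h_1(f)$ to $h_1(\gamma_tf)$. Both expressions are polynomial in $t$, so \eqref{eq:diff} applies. Taking $\gamma_t=U_2(tg)$ gives \eqref{eq:tri}.
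\end{proof}

\section{The Lie algebras $L\#\cV$ and $\cV$}\label{sec:lie}

The two lemmas of this section do not involve $\Phi$. A linear map $\alpha\colon E\to\Der(L)$ extends to an $L$-linear map on $L\otimes E$, which we denote by the same letter. When $\alpha$ is a representation of $\cV$, the space $L\otimes\cV$ is the Lie algebra $L\#\cV$, and the elements of $\ker\alpha$ commute with $L$. They play the role of the elements $\Omega_p$ of \cite{BR23}. We need the following statement also for maps that are not yet known to come from a representation.

\begin{lemma}\label{lem:rank}
Let $\alpha\colon E\to\Der(L)$ and $\beta\colon E'\to\Der(L)$ be linear maps. Define an $L$-bilinear map on $(L\otimes E)\times(L\otimes E')$ by
\[
\langle a\otimes u,b\otimes u'\rangle=ab\,[\alpha(u),\beta(u')].
\]
Then the space of those $\omega\in L\otimes E$ with $\langle\omega,L\otimes E'\rangle=0$ has codimension at most $m+m^2$ over $L$, where $m=\dim M$.
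\end{lemma}

\begin{proof}
We first show that $\langle\ker\alpha,\ker\beta\rangle=0$. Suppose that $\sum a_i\delta_i=0$ and $\sum b_j\epsilon_j=0$ in $\Der(L)$. Bracketing the first relation with $\epsilon_j$ gives $\sum_ia_i[\delta_i,\epsilon_j]=\sum_i\epsilon_j(a_i)\delta_i$. Therefore
\[
\sum_{i,j}a_ib_j[\delta_i,\epsilon_j]=\sum_i\Big(\sum_jb_j\epsilon_j\Big)(a_i)\,\delta_i=0.
\]
Since $\dim_L\Der(L)=m$, both kernels have codimension at most $m$. The pairing thus maps $\ker\alpha$ to $\mathrm{Hom}_L\big((L\otimes E')/\ker\beta,\Der(L)\big)$, which has dimension at most $m^2$.
\end{proof}

The second lemma reduces the relations of $\cV$ to triangular ones. Put
\[
\fb=A_1\partial_1+A_1x_1\partial_1,\qquad \cV'=\sum_{j\geq2}A_1\partial_j,
\]
and let $\cV_d$ be the space of vector fields whose coefficients are homogeneous of degree $d$.

\begin{lemma}\label{lem:generate}
Let $\cR\subset\cV\otimes\cV$ be a subspace stable under $\SL_n$ and under the exchange of the two factors. If $\cR$ contains $\fb\otimes(\fb+\cV')$, then $\cR=\cV\otimes\cV$.
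\end{lemma}

\begin{proof}
Put $T_{ij}=x_2^p\partial_i\otimes x_3^q\partial_j$. As $n\geq3$, the group $\SL_n$ is transitive on pairs of independent linear forms, and such pairs are dense among all pairs. So the $T_{ij}$ generate $\cV_p\otimes\cV_q$, and it suffices to show that $T_{ij}\in\cR$ for all $i,j,p,q$.

This holds by hypothesis if $i=1$ or $j=1$. After a signed permutation of the coordinates, it holds if $i\geq4$ or $j\geq4$. For the four remaining cases we apply the elements $X=x_1\partial_2$ and $Y=x_1\partial_3$ of $\fsl_n$. For $j\in\{2,3\}$,
\[
X\cdot T_{1j}=p\,x_1x_2^{p-1}\partial_1\otimes x_3^q\partial_j-T_{2j},
\]
and the first term lies in $\fb\otimes\cV'$. So $T_{22},T_{23}\in\cR$. Exchanging the factors and the coordinates $x_2,x_3$ gives $T_{33}\in\cR$. Finally,
\[
Y\cdot T_{12}=-T_{32}+q\,x_2^p\partial_1\otimes x_1x_3^{q-1}\partial_2.
\]
If $q=0$ we are done. Otherwise put $\zeta=x_1x_3^{q-1}\partial_1\in\fb$. Then
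\[
X\cdot(x_2^p\partial_1\otimes\zeta)=(p\,x_1x_2^{p-1}\partial_1-x_2^p\partial_2)\otimes\zeta-x_2^p\partial_1\otimes x_1x_3^{q-1}\partial_2.
\]
The left side is in $\cR$, and the first term on the right is in $(\fb+\cV')\otimes\fb$. Hence the last term is in $\cR$, and so is $T_{32}$.
\end{proof}

\section{Annihilators}\label{sec:ann}

\begin{definition}
Let $R$ be a commutative algebra, $E$ an $R$-module and $\alpha\colon E\to\Der(L)$ a $\C$-linear map. The \emph{annihilator} of $\alpha$ is the ideal
\[
\Ann(\alpha)=\{\,j\in L\otimes R\mid\alpha\big(j\cdot(L\otimes E)\big)=0\,\}.
\]
\end{definition}

\begin{example}
For the action of $\cV$ on $\A^n$, the annihilator is the ideal generated by the elements $f\otimes1-1\otimes f$. For the action on the tangent bundle, it contains the square of this ideal but not the ideal itself. These inclusions express the vanishing of $\Omega_1$ and $\Omega_2$ respectively.
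\end{example}

Let $I\subset L\otimes A_1$ be the annihilator of the restriction of $e_1$ to $A_1$, and put $B=(L\otimes A_1)/I$.

\begin{proposition}\label{prop:anne}
The algebra $B$ is finite-dimensional over $L$, and every nonzero element of $A_1$ is invertible in $B$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:rank} to $e_2$ on $\C[x_3]$ and $e_1$ on $A_1$. By \eqref{eq:tri}, there is a nonzero $p\in L[x_3]$ with $e_1(p\,\partial_2f)=0$ for all $f\in L\otimes A_1$. Since $\partial_2$ is surjective, $p\in I$. Permuting $x_2,\dots,x_n$, we find in $I$ a nonzero polynomial in each of these variables. Hence $\dim_LB<\infty$.

Let $0\neq q\in A_1$. The algebra $B$ has finitely many $\overline L$-points $y$. For each of them, $q(y+c)$ is a nonzero polynomial in $c\in\C^{n-1}$. So there is a translation $\tau$ of $x_2,\dots,x_n$ such that $\tau(q)$ is invertible in $B$. By \eqref{eq:equiv}, the ring automorphism $\Phi(\tau)\otimes\tau$ preserves $I$. It induces an automorphism of $B$ sending $q$ to $\tau(q)$, so $q$ is invertible.
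\end{proof}

The same mechanism shows that every representation of $\cV$ by derivations of $L$ is a differential operator, supported at finitely many points. We extend derivations of $L$ to $\overline L$ in the unique way.

\begin{proposition}\label{prop:annrho}
Let $\rho\colon\cV\to\Der(L)$ be a homomorphism of Lie algebras. There exist $r\geq1$ and a finite Galois-stable set $\{y_1,\dots,y_k\}\subset\overline L^{\,n}$ of $k\geq0$ points with the following properties.
\begin{enumerate}
\item If $\eta\in\overline L\otimes\cV$ has zero $r$-jet at every $y_s$, then $\rho(\eta)=0$.
\item $\rho(\xi)\big(f(y_s)\big)=(\xi f)(y_s)$ for all $\xi\in\cV$, $f\in A$ and all $s$.
\item The $kn$ coordinates $y_{s,i}$ are algebraically independent over $\C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $J=\Ann(\rho)\subset L\otimes A$. Fix indices $j\neq l$, and apply Lemma \ref{lem:rank} to the restriction of $\rho$ to $\C[x_j]\partial_l$ and to $\rho$ itself. We obtain a nonzero $p\in L[x_j]$ such that
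\[
\rho\big(p\,(\partial_lf)\,\partial_i-\delta_{ij}\,fp'\,\partial_l\big)=0\qquad\text{for all } i\text{ and all } f\in L\otimes A.
\]
For $i\neq j$, this says that $\rho$ kills $p\,(L\otimes A)\,\partial_i$. For $i=j$, take $f$ divisible by $p$. The second term is then killed by $\rho$, because $l\neq j$, and so $\rho$ kills $p^2(L\otimes A)\,\partial_j$. Hence $p^2\in J$. As $j$ is arbitrary, $J$ has finite codimension. Let $y_1,\dots,y_k$ be its zeros in $\overline L^{\,n}$, with maximal ideals $\fm_s$. For large $r$ the ideal $\overline L\otimes_LJ$ contains $\bigcap_s\fm_s^{r+1}$. This proves (1).

Let $\xi\in\cV$ act on $L\otimes A$ by $\hat\xi=\rho(\xi)\otimes1+1\otimes\xi$, and on $L\otimes\cV$ by $\hat\xi=\rho(\xi)\otimes1+1\otimes\mathrm{ad}\,\xi$. Then $\rho(\hat\xi\eta)=[\rho(\xi),\rho(\eta)]$, so $\hat\xi$ preserves $\ker\rho$. The rule $\hat\xi(a\eta)=\hat\xi(a)\eta+a\hat\xi(\eta)$ shows that it preserves $J$. In characteristic zero, a derivation that preserves an ideal preserves its minimal primes, so $\hat\xi(\fm_s)\subset\fm_s$. Applying this to $1\otimes f-f(y_s)\otimes1$ gives (2).

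An element of $\overline L\otimes\cV$ can be chosen with arbitrary values at the distinct points $y_s$. By (2), there is then a derivation of $\overline L$ over $\C$ with arbitrary values on the $y_{s,i}$. This proves (3).
\end{proof}

\section{Localizing the elementary subgroups}\label{sec:loc}

A priori $\Phi$ is only known to be algebraic on each line of the group $U_1(K_1)$. We show that $\Phi(U_1(f))$ depends algebraically on a finite jet of $f$. By Proposition \ref{prop:anne}, the map $A_1\to B$ extends to a ring homomorphism $K_1\to B$, $f\mapsto\bar f$. Let $\bar e\colon B\to\Der(L)$ be the $L$-linear map induced by $e_1$.

\begin{proposition}\label{prop:local}
We have $e_1(f)=\bar e(\bar f)$ for every $f\in K_1$. In particular, $e_1$ is determined by its restriction to $A_1$.
\end{proposition}

\begin{proof}
Let $0\neq q\in A_1$ and $\phi=\Phi(D_1(q))$. By \eqref{eq:equiv} and \eqref{eq:torus}, ${}^\phi e_1(f)=e_1(f/q)$. The ideal $I'=(\phi\otimes1)I$ has the same codimension as $I$. Conjugating the relations $e_1(I)=0$ by $\phi$ gives $e_1(q^{-1}I')=0$. Since $I'\subset q^{-1}I'$, we get $I'\subset I$, and hence $I'=I$. Thus $e_1(q^{-1}I)=0$.

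Now let $f=p/q$ with $p\in A_1$. Choose $b\in L\otimes A_1$ representing $\bar f$. Then $p-qb\in I$, so $f-b\in q^{-1}I$ and $e_1(f)=e_1(b)=\bar e(\bar f)$.
\end{proof}

\begin{lemma}\label{lem:family}
Let $S\subset\A^2$ be an open neighbourhood of $0$. Let $f_s=p_s/q_s$, where $p_s,q_s\in A_1$ depend polynomially on $s$, $q_s\neq0$ for all $s\in S$, and $f_0=0$. Then $\Phi(U_1(f_s))$ is a family. Its expansion at $0$ is $\exp e_1(f_s)$, where $e_1$ is applied to the Taylor coefficients of $f_s$. The same holds for $U_1^-$ and $e_1^-$.
\end{lemma}

\begin{proof}
Choose $g_1,\dots,g_N\in A_1$ such that the $e_1(g_j)$ form an $L$-basis of $\bar e(B)$. By Proposition \ref{prop:local},
\[
e_1(f)=\sum_jc_j(f)\,e_1(g_j),\qquad c_j(f)=\lambda_j(\bar f),
\]
for some $L$-linear forms $\lambda_j$ on $B$. Bracketing with $e_1(g_i)$ and using Lemma \ref{lem:basic}(1), we see that every $c_j(f)$ is killed by every $e_1(g_i)$.

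The map $t\mapsto\Phi(U_1(\sum t_jg_j))$ is a product of families, so it is a rational action of $\Ga^N$. We may assume that it comes from a regular action $a\colon\A^N\times M\to M$. The functions $c(f)=(c_j(f))_j$ are invariant under this action. Hence $z\mapsto a(t\,c(f)(z),z)$ is a rational action of $\Ga$. Its velocity is $e_1(f)$, so it equals $\Phi(U_1(tf))$.

Each $\bar q_s$ is invertible in the finite-dimensional algebra $B$. By Cramer's rule, $c_j(f_s)=\lambda_j(\bar p_s\bar q_s^{-1})$ is a rational function on $S\times M$ which is regular at the generic point of each $\{s\}\times M$. Its Taylor coefficients are obtained by applying $c_j$ to those of $f_s$. So $(s,z)\mapsto a(c(f_s)(z),z)$ is the required family, and its expansion is $\exp\big(\sum c_j(f_s)e_1(g_j)\big)$. For $U_1^-$, conjugate by $x_1\mapsto-1/x_1$.
\end{proof}

We can now differentiate $\Phi$ along the group of the $D_1(u)$.

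\begin{proposition}\label{prop:h}
For $f\in A_1$, the elements $\Phi\big(D_1((1-tf)^{\mp2})\big)$ form families near $t=0$, with velocities $\pm2h_1(f)$.
\end{proposition}

\begin{proof}
Let $p,q\in K_1$ with $u=1-pq\neq0$. Both $U_1(p)U_1^-(q)$ and $U_1^-(q/u)D_1(u^{-2})U_1(p/u)$ send $x_1$ to $(x_1+p)/(u-qx_1)$. Therefore
\[
D_1(u^{-2})=U_1^-(-q/u)\,U_1(p)\,U_1^-(q)\,U_1(-p/u).
\]
Take $p=sf$ and $q=s'$, with $s,s'\in\C$ and $u=1-ss'f\neq0$. By Lemma \ref{lem:family}, $\Psi(s,s')=\Phi(D_1(u^{-2}))$ and its inverse are families. Modulo $s^2$ and $s'^2$, the expansion of $\Psi$ at the origin is
\[
(1-s'e_1^-(1))(1+se_1(f))(1+s'e_1^-(1))(1-se_1(f))=1+2ss'h_1(f).
\]
Since $\Psi(s,s')=\Psi(ss',1)$, the family $\Psi(t,1)$ has velocity $2h_1(f)$.
\end{proof}

Taking $f=1$ gives $h_1(1)=d\Phi(x_1\partial_1)$.

\begin{corollary}\label{cor:relations}
For $f,f'\in A_1$ and $g\in\C[x_3,\dots,x_n]$,
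\begin{gather*}
[h_1(f),h_1(f')]=0,\qquad[h_1(f),e_1(f')]=-e_1(ff'),\qquad[h_1(f),e_1^-(1)]=e_1^-(f),\\
[h_2(g),e_1(f)]=e_1(gx_2\partial_2f),\qquad[h_2(g),h_1(f)]=h_1(gx_2\partial_2f).
\end{gather*}
\end{corollary}

\begin{proof}
The first identity holds because the $D_1(u)$ commute. By \eqref{eq:torus}, conjugation by $D_1((1-tf)^{-2})$ multiplies $f'\partial_1$ by $(1-tf)^2$, and conjugation by its inverse multiplies $x_1^2\partial_1$ by $(1-tf)^2$. The next two identities follow from \eqref{eq:equiv} and \eqref{eq:diff}. The last two are Lemma \ref{lem:basic}(2) for $\gamma_t=D_2((1-tg)^2)$.
\end{proof}

\section{The representation of $\cV$}\label{sec:rep}

The group $\SL_n$ acts on $\cV\oplus\Der(L)$ by conjugation, through $\Phi$ on the second summand, and $\fsl_n$ acts through $d\Phi$. Note that $d\Phi(x_j\partial_i)=e_i(x_j)$ for $j\neq i$, and $d\Phi(x_i\partial_i)=h_i(1)$. We will use the following observation. If $\delta$ has a flow and $\mathrm{ad}\,\delta$ is nilpotent on $w$, then conjugation of $w$ by the flow is given by the finite sum $\exp(t\,\mathrm{ad}\,\delta)w$, since the two have the same Taylor expansion. In particular, a finite-dimensional $\fsl_n$-submodule of $\cV\oplus\Der(L)$ is stable under $\SL_n$.

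\begin{lemma}\label{lem:rho}
There is an $\SL_n$-equivariant linear map $\rho\colon\cV\to\Der(L)$ such that $\rho(f\partial_i)=e_i(f)$ and $\rho(fx_i\partial_i)=h_i(f)$ for all $i$ and all $f\in A_i$.
\end{lemma}

\begin{proof}
We construct the graph of $\rho$ on $\cV_d$. Recall that the divergence-free fields form an irreducible $\fsl_n$-submodule $\cV_d^0\subset\cV_d$, and that $\cV_d/\cV_d^0$ is irreducible for $d\geq1$. Recall also that a highest weight module is finite-dimensional and irreducible if its highest vector is killed by a power of each negative simple root vector \cite[\S21]{Hum72}. We take the $x_j\partial_i$ with $i<j$ as positive root vectors, so the negative simple ones are the $x_i\partial_{i+1}$. Put
\[
\tilde e_i(f)=(f\partial_i,e_i(f)),\qquad\tilde h_i(f)=(fx_i\partial_i,h_i(f)).
\]
All the brackets used below are given by Lemma \ref{lem:basic} and Corollary \ref{cor:relations}. In particular, the subalgebra $\fsl_{n-1}$ of the variables $x_2,\dots,x_n$ acts on $\tilde e_1(f)$ and $\tilde h_1(f)$ through its action on $f$.

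The element $\tilde e_1(x_n^d)$ is a weight vector killed by the positive root vectors. It is killed by a power of $x_i\partial_{i+1}$ for each $i\geq2$. The operator $x_1\partial_2$ sends it to $-\tilde e_2(x_n^d)$, and then to $0$. So it generates an irreducible module $W^0$, which projects isomorphically onto $\cV_d^0$. By the action of $\fsl_{n-1}$, the module $W^0$ contains $\tilde e_1(f)$ for all $f\in A_1$ homogeneous of degree $d$. By the action of signed permutations, it contains the corresponding $\tilde e_i(f)$ for all $i$. This settles the case $d=0$.

For $d\geq1$, consider the weight vector $\theta=\tilde h_1(x_n^{d-1})$. It is killed by $x_j\partial_i$ for $2\leq i<j$, and by a power of $x_i\partial_{i+1}$ for $i\geq2$. For $j\geq2$ we have
\[
x_j\partial_1\cdot\theta=\tilde e_1(x_jx_n^{d-1})\in W^0,\qquad x_1\partial_2\cdot\theta=-\tilde e_2(x_1x_n^{d-1})\in W^0.
\]
Let $W$ be the module generated by $W^0$ and $\theta$. Then $W/W^0$ is irreducible. It maps nontrivially to $\cV_d/\cV_d^0$, hence isomorphically. So $W$ is the graph of an equivariant map on $\cV_d$. As before, $W$ contains $\tilde h_i(f)$ for all $i$ and all $f\in A_i$ homogeneous of degree $d-1$.
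\end{proof}

For $1\leq j\leq n$, put
\[
\xi_j=x_1\sum_{i=1}^jx_i\partial_i.
\]
This field is straight, as one sees in the coordinates $-1/x_1$, $x_2/x_1,\dots,x_j/x_1$, $x_{j+1},\dots,x_n$. Its flow divides $x_1,\dots,x_j$ by $1-tx_1$. Let $\cX$ be the set of conjugates, under $\SL_n\ltimes\C^n$, of the fields $\xi_j$ and of the fields $f\partial_1$ and $fx_1^2\partial_1$ with $f\in A_1$. The span of $\cX$ contains all divergence-free fields. It also contains fields of any given divergence, because it is stable under $\SL_n\ltimes\C^n$ and $x_2^dx_1^2\partial_1$ has divergence $2x_1x_2^d$. So $\cX$ spans $\cV$.

\begin{theorem}\label{thm:rep}
The map $\rho$ is a homomorphism of Lie algebras, and $\rho(\xi)=v(\xi)$ for every $\xi\in\cX$.
\end{theorem}

\begin{proof}
Let $\cR\subset\cV\otimes\cV$ be the kernel of $\xi\otimes\eta\mapsto[\rho(\xi),\rho(\eta)]-\rho([\xi,\eta])$. It is stable under $\SL_n$ and under the exchange of factors. By Lemma \ref{lem:basic} and Corollary \ref{cor:relations}, it contains $\fb\otimes\fb$, as well as $\fb\otimes g\partial_2$ and $\fb\otimes gx_2\partial_2$ for $g\in\C[x_3,\dots,x_n]$. The fields $g\partial_2$ and $gx_2\partial_2$ generate $\cV'$ as an $\fsl_{n-1}$-module, and $\fb$ is stable under $\fsl_{n-1}$. Hence $\fb\otimes\cV'\subset\cR$. By Lemma \ref{lem:generate}, $\rho$ is a homomorphism.

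Since $\mathrm{ad}\,\partial_i$ is locally nilpotent on $\cV$, the observation at the start of this section shows that $\rho$ is also equivariant under translations. By \eqref{eq:equiv}, it remains to compare $\rho$ and $v$ on the fields $\xi_j$ and $fx_1^2\partial_1$.

For $j\geq2$ we have $\exp(t\xi_j)\exp(-t\xi_{j-1})=D_j((1-tx_1)^{-1})$. Square this identity, apply $\Phi$, and take velocities. By Proposition \ref{prop:h},
\[
v(\xi_j)-v(\xi_{j-1})=h_j(x_1)=\rho(\xi_j)-\rho(\xi_{j-1}).
\]
So $z=v(\xi_j)-\rho(\xi_j)$ does not depend on $j$. Taking $j=1$ and using the definition of $h_1$, we get
\[
[e_1(x_2),z]=2h_1(x_2)-\rho([x_2\partial_1,x_1^2\partial_1])=0.
\]
Now take $j=n$. Let $\epsilon=\sum x_i\partial_i$. For a linear form $\ell$, the field $\ell\epsilon$ lies in the Lie algebra of $\PGL_{n+1}$. The map $\ell\mapsto z_\ell=d\Phi(\ell\epsilon)-\rho(\ell\epsilon)$ is $\fsl_n$-equivariant, and $z_{x_1}=z$. Thus $z_{x_2}=[e_1(x_2),z]=0$. The module of linear forms is irreducible, so $z=0$.

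Finally, Corollary \ref{cor:relations} gives
\[
e_1^-(f)=[h_1(f),v(\xi_1)]=\rho([fx_1\partial_1,x_1^2\partial_1])=\rho(fx_1^2\partial_1).\qedhere
\]
\end{proof}

\section{Global theory of Cremona actions}\label{sec:global}

Let $\Gamma_n\subset\Cr_n$ be the subgroup generated by $\PGL_{n+1}$, the group $\GL_n(\Z)$ of monomial maps, and the $U_1(f)$ with $f\in K_1$. It contains the standard Cremona involution, the tame automorphisms of $\A^n$, and the group $\mathrm{PSL}_2(K_1)$ acting on $x_1$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\geq3$, let $M$ be a variety of any dimension, and let $\Phi\colon\Cr_n\to\Bir(M)$ be an algebraic homomorphism. There is a natural action $\Phi^{\nat}\colon\Cr_n\to\Bir(M)$ such that $\Phi(g)=\Phi^{\nat}(g)$ for all $g\in\Gamma_n$.
\end{theorem}

The proof takes up the next subsection.

\subsection{The natural bundle associated to $\Phi$}

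Apply Proposition \ref{prop:annrho} to the representation $\rho$ of Theorem \ref{thm:rep}. The field $L'=L(y_{s,i})$ is Galois over $L$, and its Galois group $H$ acts faithfully on the points $y_1,\dots,y_k$. So $H\subset S_k$. By Proposition \ref{prop:annrho}(3), a model $M'$ of $L'$ has an $H$-equivariant dominant map to $(\A^n)^k$. Put
\[
Y=P_r^k,\qquad N=M'\times_{(\A^n)^k}Y\cong M'\times G_r^k,\qquad Q=\C(N).
\]
The field $Q$ is generated by $L$ and $\C(Y)$. The group $\cG=G_r^k\rtimes H$ acts rationally on $N$, and $Q^{\cG}=L$.

By Proposition \ref{prop:annrho}(2), the actions of $\cV$ on $M'$ and on $Y$ agree on $(\A^n)^k$. Together they define a homomorphism $\rho_N\colon\cV\to\Der(Q)$, whose values commute with $\cG$. Let $\cD$ be the $Q$-span of $\rho_N(\cV)$, which is closed under brackets, and let $Z\subset Q$ be the subfield killed by $\cD$.

\begin{lemma}\label{lem:connection}
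Restriction to $\C(Y)$ gives an isomorphism $\cD\cong Q\otimes_{\C(Y)}\Der(\C(Y))$. Moreover, $\rho_N(\xi)$ has a flow for every $\xi\in\cX$.
\end{lemma}

\begin{proof}
The points $y_s$ are distinct, so an element of $Q\otimes\cV$ can have arbitrary $r$-jets at them. By \eqref{eq:frames}, the restriction map is surjective. If an element of $Q\otimes\cV$ kills $\C(Y)$, then its $r$-jets at the $y_s$ vanish, again by \eqref{eq:frames}. By Proposition \ref{prop:annrho}(1), it kills $L$ as well, and hence $Q$.

For $\xi\in\cX$, the homomorphism $\exp(t\rho_N(\xi))$ maps $\C(Y)$ into $\C(Y)(t)$. It maps $L$ into $L(t)$ by Theorem \ref{thm:rep}. So it maps $Q$ into $Q(t)$.
\end{proof}

Thus $\cD$ is a flat connection on $N$ over $Y$. We show first that its leaves are algebraic, and then that it has no monodromy.

\begin{lemma}\label{lem:leaves}
The fields $Z$ and $\C(Y)$ are algebraically independent over $\C$, and $Q$ is finite over their compositum.
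\end{lemma}

\begin{proof}
Let $u_1,\dots,u_m$ be a transcendence basis of $\C(Y)$. By Lemma \ref{lem:connection}, $\cD$ contains derivations dual to the $du_i$. They kill $Z$, so the $u_i$ are algebraically independent over $Z$.

Choose a basis $\delta_1,\dots,\delta_m$ of $\cD$ inside $\rho_N(\cX)$. Let $q$ be a general point of $N$, and let $N_0$ be the component through $q$ of its fibre over $Y$. Composing the flows of the $\delta_i$ gives a rational map $\A^m\times N_0\dashrightarrow N$. It is \'etale at $(0,q)$, so $\C(\A^m\times N_0)$ is a finite extension of $Q$. By the Frobenius theorem, this map sends each $\A^m\times\{q'\}$, near $(0,q)$, into a leaf of $\cD$. Hence the elements of $\cD$, extended to $\C(\A^m\times N_0)$, kill $\C(N_0)$.

If an element algebraic over $Q$ is killed by $\cD$, then so are the coefficients of its monic minimal polynomial. Therefore $\C(N_0)$ is algebraic over $Z$, and $Z$ has transcendence degree at least $\dim N-m$.
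\end{proof}

\begin{lemma}\label{lem:monodromy}
The field $Q$ is generated by $Z$ and $\C(Y)$.
\end{lemma}

\begin{proof}
The field $Z$ is algebraically closed in $Q$. So $\overline Q=\overline Z\otimes_ZQ$ is a field. It is a finite extension of the function field of $\overline Y=Y_{\overline Z}$, and we must show that its degree is one. The flows of the $\rho_N(\xi)$, $\xi\in\cX$, fix $Z$. Hence the birational maps $\varphi_t$ of $\overline Y$ induced by $\exp(t\xi)$, $t\in\C$, lift to automorphisms of $\overline Q$.

Suppose that $\overline Q$ ramifies over a prime divisor $\Delta\subset\overline Y$. The locus where two of the $k$ base points coincide has codimension $n$. Outside it, the fields coming from $\cX$ span the tangent spaces of $\overline Y$. So one of them, say $\xi$, is not tangent to $\Delta$. The explicit formulas show that the flow of $\xi$ is regular near $\{0\}\times\overline Y$, and that $\varphi_t$ is a local isomorphism at the generic point of $\Delta$ for all but finitely many $t$. For these $t$, the divisor $\varphi_t(\Delta)$ is also a branch divisor. As there are only finitely many branch divisors, the flow preserves $\Delta$, which is a contradiction. By purity of the branch locus \cite[X.3.1]{SGA1}, the normalization of $\overline Y$ in $\overline Q$ is \'etale over $\overline Y$.

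The variety $\overline Y$ is the product of an affine space and $\GL_n^k$. Let $J_s$ be the determinant on the $s$-th copy of $\GL_n$. Every connected \'etale cover of $\overline Y$ is pulled back from $\Gm^k$ along $(J_1,\dots,J_k)$. If our cover is nontrivial, there are thus a prime $p$, integers $a_s$ not all divisible by $p$, and $w\in\overline Q$ with $w^p=\prod_sJ_s^{a_s}$.

The Jacobian of $\exp(\xi_j)$ is $(1-x_1)^{-(j+1)}$. Applying the lift of $\exp(\xi_j)$ to $w$, we see that $\prod_s(1-y_{s,1})^{(j+1)a_s}$ is a $p$-th power in $\overline Q$. Comparing $j=1$ and $j=2$, so is $\prod_s(1-y_{s,1})^{a_s}$. Then $\overline Q$ ramifies over the divisor $y_{s,1}=1$ whenever $p\nmid a_s$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F$ be a model of $Z$. By Lemmas \ref{lem:leaves} and \ref{lem:monodromy}, $Q=\C(Y\times F)$, and $\rho_N$ is the action of $\cV$ on the first factor. The group $\cG$ commutes with $\rho_N$, so it preserves $Z$ and acts rationally on $F$. We may assume that this action is regular. The equality $L=\C(P_r^k\times F)^{\cG}$ now defines a natural action $\Phi^{\nat}$.

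Let $\Gamma$ be the subgroup of $\Cr_n$ on which $\Phi$ and $\Phi^{\nat}$ agree. For $\xi\in\cX$, the rational actions $\Phi(\exp t\xi)$ and $\Phi^{\nat}(\exp t\xi)$ both have velocity $\rho(\xi)$. So $\exp(t\xi)\in\Gamma$. The translations and the $\SL_n$-conjugates of the $\exp(t\xi_n)$ generate $\PGL_{n+1}$, which is therefore contained in $\Gamma$.

Next, $\Gamma$ contains $U_1(1)U_1^-(1)U_1(1)$, which is the map $x_1\mapsto-1/x_1$. It also contains $\exp(\xi_2)\exp(-\xi_1)=D_2((1-x_1)^{-1})$. Combining these with affine maps, we get $x_1\mapsto1/x_1$ and $x_2\mapsto x_1x_2$. Together with the permutations, they generate $\GL_n(\Z)$.

Finally, the maps $e_1$ attached to the algebraic homomorphisms $\Phi$ and $\Phi^{\nat}$ agree on $A_1$. By Proposition \ref{prop:local}, they agree on $K_1$. Hence $U_1(K_1)\subset\Gamma$, and $\Gamma_n\subset\Gamma$.
\end{proof}

\subsection{The extension problem}

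Natural actions are defined on all of $\Cr_n$. So Theorem \ref{thm:main} has the following immediate consequence.

\begin{corollary}\label{cor:extend}
For $n\geq3$, a rational action of $\PGL_{n+1}$ on a variety $M$ extends to a homomorphism $\Cr_n\to\Bir(M)$ if and only if it is the restriction of a natural action. If it extends and is nontrivial, then for some $k\geq1$ there is a dominant rational map $M\dashrightarrow\Sym^k\bP^n$ which is equivariant under $\Gamma_n$.
\end{corollary}

\begin{corollary}\label{cor:quadrics}
For $n\geq3$, the action of $\PGL_{n+1}$ on the space of quadrics in $\bP^n$ does not extend to $\Cr_n$. Neither does its action on the Grassmannian of $j$-planes in $\bP^n$, for $1\leq j\leq n-1$.
\end{corollary}

\begin{proof}
Each of these actions has a dense orbit, on which an equivariant rational map to $\Sym^k\bP^n$ would be regular. The identity component of the stabilizer would then fix a point of $\bP^n$. This is false for a smooth quadric and for a linear subspace of positive dimension.
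\end{proof}

Below dimension $2n$ the list is short. For $n\geq3$, it extends the classification of \cite{Ure18} in dimension $n+1$.

\begin{corollary}
Let $n\geq3$ and $\dim M<2n$. Let $\Phi\colon\Cr_n\to\Bir(M)$ be algebraic and nontrivial on $\PGL_{n+1}$. Then $M$ is $\Gamma_n$-equivariantly birational to one of
\[
\bP^n\times T,\qquad\omega_{\bP^n}^{\otimes l}\times T\quad(l\geq1),\qquad\bP(T\bP^n),\qquad\bP(T^*\bP^n),
\]
where $T$ is a variety with trivial action and $\omega_{\bP^n}^{\otimes l}$ is the total space of a power of the canonical bundle.
\end{corollary}

\begin{proof}
We must have $k=1$ and $\dim F\leq n-1$. Suppose that $\SL_n\subset G_r$ acts trivially on $F$. The normal closure of $\SL_n$ in $G_r$ is the kernel of the determinant, so $G_r$ acts through $\Gm$. A $\Gm$-variety is birational either to a trivial one or to $(\Gm/\mu_l)\times T$. This gives the first two cases.

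Otherwise, recall that a proper closed subgroup of $\SL_n$ has codimension at least $n-1$, with equality only for the stabilizers of lines and hyperplanes. So $F$ is $\bP^{n-1}$ or its dual. The action on $F$ is a surjection $G_r\to\PGL_n$, which kills the radical of $G_r$. This gives the last two cases.
\end{proof}

\begin{example}\label{ex:sharp}
Both restrictions in Theorem \ref{thm:main} are needed. For $n=2$, the action on conics extends to $\Cr_2$ \cite{Giz99}, while the proof of Corollary \ref{cor:quadrics} shows that it is not natural. For $n\geq3$, Blanc, Lamy and Zimmermann constructed surjective homomorphisms $\Cr_n\to\Z/2\Z$ \cite{BLZ21}. These are trivial on the simple group $\PGL_{n+1}$, so they define nontrivial algebraic actions of $\Cr_n$ on $\bP^1$. The only natural action on a curve is the trivial one. Hence $\Phi$ and $\Phi^{\nat}$ need not agree on all of $\Cr_n$.
\end{example}

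\end{document}
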